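# Three-Source Extractors with Error $2^{-\Omega(k/\log n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit extractor for three independent $n$-bit sources of min-entropy $k$, with error $2^{-\Omega(k/\log n)}$, for every $k\ge C\log n$. Equivalently, error $\varepsilon$ needs min-entropy $O(\log n\cdot\log(1/\varepsilon))$. For $k\ge C\log^2 n$ the extractor outputs almost all of the entropy, and a variant works for one source together with a two-block source. Li's three-source extractor needs $k\ge\log^{12}n$ and has error $2^{-k^{\Omega(1)}}$. With a constant number of sources we obtain negligible error at min-entropy $\log^{1+\eta}n$, for any $\eta>0$.

The main ingredient is a two-source condenser that evaluates a polynomial modulo many different primes and outputs the signs of sums of cosines. It uses no alternating extraction and no correlation breakers. Our three-source error exponent is a factor $\log n$ short of optimal.

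## 1 Introduction

Many algorithms and protocols assume uniform random bits, while physical sources supply biased and correlated ones. A *randomness extractor* converts the second kind into the first. The quality of a source is measured by its min-entropy.

**Definition 1.1.** The *min-entropy* of $X$ is $H_\infty(X)=-\log\max_x\Pr[X=x]$. An *$(n,k)$-source* is a random variable on $\{0,1\}^n$ with min-entropy at least $k$.

No fixed function extracts from every such source, so one asks for several independent ones.

**Definition 1.2.** A function $\mathsf{IExt}:(\{0,1\}^n)^t\to\{0,1\}^m$ is a *$t$-source extractor* for min-entropy $k$ with error $\varepsilon$ if its output on any $t$ independent $(n,k)$-sources is within statistical distance $\varepsilon$ of uniform. It is *explicit* if it is computable in time $\mathrm{poly}(n)$.

A random function works for two sources with $k=O(\log(n/\varepsilon))$. Explicit constructions began with Chor and Goldreich [CG88], who needed entropy rate above $1/2$. Bourgain [Bou05] went slightly below $1/2$. Using more sources, a line of work including [BIW06, Raz05, Rao09] led to Li's three-source extractor [Li15], which has $k\ge\log^{12}n$ and error $2^{-k^{\Omega(1)}}$.

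Later progress has mostly concerned two sources. Chattopadhyay and Zuckerman [CZ19] reached polylogarithmic entropy with error $n^{-\Omega(1)}$, and Li [Li23] reached entropy $O(\log n)$ with constant error. Cryptography, however, needs negligible error $n^{-\omega(1)}$. For two sources this was recently achieved at every constant entropy rate [Li26, Lew26], and by Doron and Goodman [DG26] at entropy $n^{1-c}$ for some constant $c>0$.

At lower entropy, every known construction with negligible error uses at least three sources. Ben-Aroya, Cohen, Doron and Ta-Shma [BCDT19] built low-error two-source condensers for polylogarithmic entropy. Chattopadhyay and Goodman [CG25] gave a leakage-resilient counterpart of Li's extractor. To our knowledge, the parameters of [Li15] remain the best stated for three sources in this regime.

### 1.1 Our results

Throughout, $2\le n$ and $k\le n$. Our main theorem lowers both the entropy and the error.

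**Theorem 1.3.** *There is a constant $C$ such that, for all $k\ge C\log n$, there is an explicit three-source extractor for min-entropy $k$ with $\Omega(k/\log n)$ output bits and error $2^{-\Omega(k/\log n)}$.*

*For every constant $\eta>0$, if $k\ge C_\eta\log^2n$, then the output length can be raised to $(3-\eta)k$, still with error $2^{-\Omega(k/\log n)}$.*

The error is therefore negligible as soon as $k=\omega(\log^2n)$. In the range $k\ge\log^{12}n$ it is at most $2^{-\Omega(k^{11/12})}$, whereas the bound proved in [Li15] is no smaller than $2^{-O(k^{1/3})}$.

The main theorem of [Li15] also covers block sources and is strong in both inputs. We improve that form too.

**Theorem 1.4.** *For every constant $\eta>0$ and all $k\ge C_\eta\log^2n$, there is an explicit function $\mathsf{BExt}$ with $(1-\eta)k$ output bits and the following property. If $X$ is an $(n,k)$-source and $Y=(Y_1,Y_2)$ is an independent $(k,k)$-block source with $n$-bit blocks, then $\mathsf{BExt}(X,Y)$ is $2^{-\Omega(k/\log n)}$-close to uniform given $X$, and also given $Y$.*

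For entropy $\log^{2+\eta}n$, Li uses $\lceil14/\eta\rceil+2$ sources. We save a further factor of $\log n$ in the entropy.

**Theorem 1.5.** *For every constant $0<\eta<1$ and all $k\ge C_\eta\log^{1+\eta}n$, there is an explicit extractor for $2\lceil1/\eta\rceil+4$ independent $(n,k)$-sources, with $0.9k$ output bits and error $2^{-\Omega(k/(\log^\eta n+\log k))}$.*

All three results rest on a condenser whose output has high min-entropy exactly, with no error term.

**Theorem 1.6.** *For every constant $0<\delta<1/2$, all $m\ge1$ and all $k\ge C_\delta\,m\log n$, there is an explicit $\mathsf{Cond}:(\{0,1\}^n)^2\to\{\pm1\}^m$ such that any two independent $(n,k)$-sources satisfy*
$$\Pr[\mathsf{Cond}(X,Y)=w]\le(1/2+\delta)^m\qquad\text{for every }w.$$

The case $m=1$ is the two-source theorem of [Li23], of which we obtain a different proof.

We do not reach the optimal error $2^{-\Omega(k)}$, and we do not obtain negligible error from two sources. At linear entropy, [Li26] has smaller error than ours. Table 1 compares the results.

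| Construction | Sources | Min-entropy | Output | Error |
|---|---|---|---|---|
| [Li26] | 2 | $\delta n$ | $\Omega(n)$ | $2^{-\Omega(n)}$ |
| [DG26] | 2 | $n^{1-c}$ | $2k-o(k)$ | $2^{-n^{\Omega(1)}}$ |
| [CZ19] | 2 | $\mathrm{polylog}\,n$ | 1 | $n^{-\Omega(1)}$ |
| [Li23] | 2 | $O(\log n)$ | 1 | constant |
| [Li15] | 3 | $\log^{12}n$ | $0.9k$ | $2^{-k^{\Omega(1)}}$ |
| [Li15] | $\lceil14/\eta\rceil+2$ | $\log^{2+\eta}n$ | $0.9k$ | $2^{-k^{\Omega(1)}}$ |
| This work | 3 | $C\log n$ | $\Omega(k/\log n)$ | $2^{-\Omega(k/\log n)}$ |
| This work | 3 | $C\log^2n$ | $(3-\eta)k$ | $2^{-\Omega(k/\log n)}$ |
| This work | $2\lceil1/\eta\rceil+4$ | $C\log^{1+\eta}n$ | $0.9k$ | $2^{-\Omega(k/(\log^\eta n+\log k))}$ |

**Table 1.** Explicit extractors for independent sources.

## 2 Overview of the Constructions and Techniques

This section is informal.

### 2.1 A brief review of earlier constructions

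Li [Li15] uses two sources to build a table of $\mathrm{poly}(n)$ rows, most of which are nearly $r$-wise independent. He then shrinks the table and finishes with the third source. Later work applies a resilient function to such a table [CZ19], in particular majority [CS16, BDT17]. The condenser of [BCDT19] applies a resilient function many times in parallel, and we follow that plan.

In these works the independence comes from alternating extraction. The error for an $r$-tuple of rows must be about $n^{-r}$, so each row uses seeds of at least $r\log n$ bits. A tuple then costs at least $r^2\log n$ bits of entropy.

### 2.2 The new construction

Our table has $Q=\mathrm{poly}(n)$ rows, and an $r$-tuple costs only $O(r\log n)$ bits. We do not show that any particular tuple is independent. We show instead that the biases of all $r$-tuples add up to at most $Q^{(1/2-\Omega(1))r}$. This is enough for sums of rows to have nearly Gaussian moments.

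Each row receives one symbol of a folded Reed–Solomon encoding of each source. By list recovery, only about $Q^{\rho r}$ tuples receive data of entropy rate less than $\rho$. So it suffices to prove cancellation for tuples of rate slightly *below* $1/2$.

Two rows that receive identical data show the difficulty: their rate is $1/2$, and their values could cancel each other. We avoid this by letting every row compute modulo its own prime. By the Chinese remainder theorem, a tuple then performs a single computation in $\mathbb Z_q$, where $q$ is the product of its primes. This ring has no diagonal subring, and the sum-product theorem for squarefree moduli [BGS10] takes us below rate $1/2$, uniformly in $r$.

Passing rate $1/2$ by an incidence bound is Bourgain's idea [Bou05]. Sum-product estimates were used to break correlations in [CZ14, Li23].

Finally, we split the rows into $m$ groups and output the sign of each group's sum. For most fixings $y$ of the middle source, $\mathsf{Cond}(X,y)$ and $\mathsf{Cond}(Z,y)$ are independent and have entropy rate $0.9$. Their product in a finite field gives the three-source extractor. Strong two-source condensers are also a key tool in [CG25].

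**Organization.** Section 3 lists the tools we quote. Section 4 proves the exponential sum estimate. Section 5 gives the constructions, and Section 6 states open problems.

## 3 Preliminaries

Logarithms are base 2, and $e_p(a)=\exp(2\pi\sqrt{-1}\,a/p)$. We ignore the rounding of output lengths. For $x\in\{0,1\}^n$ put
$$g_x(u)=\sum_{i=1}^n x_iu^i.$$

### 3.1 Probability distributions

A *subdistribution* is a nonnegative function of total weight at most 1. We say that $V$ is *$\varepsilon$-uniform given $A$* if $(V,A)$ is within statistical distance $\varepsilon$ of $(U,A)$, where $U$ is uniform and independent of $A$.

A pair $(Y_1,Y_2)$ is a *$(k,k)$-block source* if $Y_1$ has min-entropy at least $k$, and so does $Y_2$ given any value of $Y_1$.

**Lemma 3.1** ([MW97]). *Conditioning on an $\ell$-bit random variable lowers min-entropy by at most $\ell+\log(1/\varepsilon)$, except with probability $\varepsilon$.*

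### 3.2 Seeded extractors

A function $\mathsf{Ext}$ is a *strong $(k,\varepsilon)$-extractor* if $\mathsf{Ext}(X,U)$ is $\varepsilon$-uniform given $U$, for every source $X$ of min-entropy at least $k$ and an independent uniform seed $U$.

**Lemma 3.2.** *Let $A,B$ be independent given $\Pi$. Let $V$ be a function of $(B,\Pi)$ that is $\varepsilon_1$-uniform given $\Pi$. Suppose $A$ has min-entropy at least $k$ given $\Pi$, except with probability $\varepsilon_2$. If $\mathsf{Ext}$ is a strong $(k,\varepsilon)$-extractor, then $\mathsf{Ext}(A,V)$ is $(\varepsilon+\varepsilon_1+\varepsilon_2)$-uniform given $(B,\Pi)$.*

*Proof.* The distance from uniform is the expectation of a $[0,1]$-valued function of $(V,\Pi)$. Replacing $V$ by a uniform seed changes this expectation by at most $\varepsilon_1$. After the replacement it is at most $\varepsilon+\varepsilon_2$. ∎

### 3.3 Prerequisites from previous work

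**Theorem 3.3** ([GUV09]). *For every $\eta>0$ there is $c>0$ such that, for $\varepsilon\ge2^{-ck}$, there is an explicit strong $(k,\varepsilon)$-extractor on $n$ bits with seed length $O(\log(n/\varepsilon))$ and output length $(1-\eta)k$.*

**Theorem 3.4** ([CG88, DEOR04]). *Let $m$ be even and let $A,B$ be independent $(m,0.9m)$-sources. The first $m/2$ bits of their product in $\mathbb F_{2^m}$ are $2^{-0.15m}$-uniform given $A$, and also given $B$.*

**Theorem 3.5** ([Raz05]). *There is a constant $C$ such that, for $C\log n\le m\le k/5$, there is an explicit function $\mathsf{Raz}$ with $m/40$ output bits and the following property. For an $(m,0.9m)$-source $R$ and an independent $(n,k)$-source $Y$, the string $\mathsf{Raz}(R,Y)$ is $2^{-\Omega(m)}$-uniform given $R$.*

**Theorem 3.6** (Weil; see [LN97]). *If $p$ is prime and $f\in\mathbb F_p[u]$ has degree between $1$ and $n<p$, then $|\sum_u e_p(f(u))|\le n\sqrt p$.*

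The next statement is a special case of the sum-product theorem of Bourgain, Gamburd and Sarnak. Bourgain [Bou08] extended it to all moduli.

**Theorem 3.7** ([BGS10]). *There are constants $\varepsilon_0,\delta_0>0$ such that the following holds for all sufficiently large squarefree $q$. Let $A\subseteq\mathbb Z_q$ satisfy $|A|<q^{3/4}$, and $|A\bmod q_1|>q_1^{1/50}$ for every divisor $q_1>q^{\varepsilon_0}$ of $q$. Then $|A+A|+|A\cdot A|>q^{\delta_0}|A|$.*

For nonempty finite sets in an abelian group, the *Ruzsa distance* is $\mathrm d(A,B)=\log\big(|A-B|/\sqrt{|A||B|}\big)$.

**Lemma 3.8** (see [TV06]).

1. *(Ruzsa) The distance $\mathrm d$ is symmetric and satisfies the triangle inequality.*
2. *(Plünnecke) If $|A+B|\le L|A|$, then the $h$-fold sumset of $B$ has size at most $L^h|A|$.*
3. *(Balog–Szemerédi–Gowers) Let $L\ge2$ and $|A|,|B|\le Lv$. Suppose some set of at least $v^2/L$ pairs $(a,b)\in A\times B$ has at most $Lv$ differences $a-b$. Then there are $A'\subseteq A$ and $B'\subseteq B$, each of size at least $L^{-O(1)}v$, with $|A'-B'|\le L^{O(1)}v$.*

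## 4 Exponential Sums Modulo Many Primes

Let $p_1,\dots,p_r$ be distinct primes in $(P,2P]$, with product $q$. For $T\subseteq[r]$ put $q_T=\prod_{j\in T}p_j$. We view elements of $\mathbb Z_q$ and of $\mathbb Z_q^2$ as vectors with $r$ coordinates, and write $u_T$ for $u\bmod q_T$. A *$T$-fiber* is a set of the form $\{u:u_T=v\}$. For a point $\zeta=(a,b)\in\mathbb Z_q^2$ and a slope $\xi\in\mathbb Z_q$, put $\pi_\xi(\zeta)=a\xi+b$.

**Definition 4.1.** A set $E\subseteq\mathbb Z_q$ is *$K$-thin* if, for every $T\subseteq[r]$, it has at most $K\sqrt{q/q_T}$ elements in each $T$-fiber. In particular, $|E|\le K\sqrt q$.

Subdistributions $\alpha$ on $\mathbb Z_q^2$ and $\beta$ on $\mathbb Z_q$ form a *$\gamma$-rich pair* if there are $\rho_1,\dots,\rho_r\in[0,1]$, with sum at least $(1/2-\gamma)r$, such that for all $T$ and $v$,
$$\alpha(\zeta_T=v)\le P^{-2\rho(T)},\qquad \beta(\xi_T=v)\le P^{-\rho(T)},\qquad\text{where }\rho(T)=\sum_{j\in T}\rho_j.$$

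We first prove an incidence bound. Steps 3 and 4 of the proof adapt the way Bourgain [Bou09] derives such bounds from sum-product estimates in prime fields.

**Lemma 4.2.** *There is an absolute constant $0<\gamma<1/100$ such that the following holds for all sufficiently large $P$ and all $r\ge1$. Put $K=P^{\gamma r}$. If $(\alpha,\beta)$ is $\gamma$-rich and $E_\xi$ is $K$-thin for every $\xi$, then*
$$\sum_\xi\beta(\xi)\,\alpha\big(\pi_\xi^{-1}(E_\xi)\big)\le1/K.$$

*Proof.* Take $P\ge2^{1/\gamma}$, so that $2^r\le K\le q^\gamma$. Write $A\lesssim B$ for $A\le K^{O(1)}B$. All implied constants are independent of $\gamma$, $r$ and $P$, and we choose $\gamma$ small in terms of them. Note that $P^{|T|}\le q_T\lesssim P^{|T|}$ and $P^{-2\rho([r])}\lesssim1/q$.

Put $W_\xi=\pi_\xi^{-1}(E_\xi)$, and suppose the sum exceeds $1/K$. Restrict $\beta$ to the slopes with $\alpha(W_\xi)\ge1/(2K)$. The restricted $\beta$ has total weight at least $1/(2K)$.

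**Step 1: the slopes are spread out.** We claim that
$$\beta(\xi_T=v)\lesssim q_T^{-1/20}\qquad\text{for all }T,v.\tag{1}$$
For $D\subseteq[r]$, let $\Sigma_D$ be the sum of $\beta(\xi)\beta(\xi')\alpha(W_\xi\cap W_{\xi'})$ over pairs $\xi,\xi'$ that agree exactly on $D$. If $\rho(D)\ge|D|/5$, richness of $\beta$ gives $\Sigma_D\le P^{-|D|/5}$.

Suppose instead that $\rho(D)<|D|/5$. For $\zeta\in W_\xi\cap W_{\xi'}$, the values $\pi_\xi(\zeta)$ and $\pi_{\xi'}(\zeta)$ agree on $D$, and together they determine $\zeta_{D^c}$. By thinness there are at most $K^2q/\sqrt{q_D}$ such pairs of values. Each value of $\zeta_{D^c}$ has weight at most $P^{-2\rho(D^c)}\lesssim q_D^{2/5}/q$.

In both cases, then, $\Sigma_D\lesssim q_D^{-1/10}$. By Cauchy–Schwarz,
$$\Big(\frac{\beta(\xi_T=v)}{2K}\Big)^2\le\sum_\zeta\alpha(\zeta)\Big(\sum_{\xi:\,\xi_T=v}\beta(\xi)\mathbf 1[\zeta\in W_\xi]\Big)^2\le\sum_{D\supseteq T}\Sigma_D\lesssim q_T^{-1/10}.$$
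This proves (1).

**Step 2: a change of coordinates.** Hölder's inequality gives
$$\sum_{\xi_0,\xi_1,\xi}\beta(\xi_0)\beta(\xi_1)\beta(\xi)\,\alpha(W_{\xi_0}\cap W_{\xi_1}\cap W_\xi)\ge(2K)^{-6}.$$
Classify the triples by the set $D$ of coordinates in which some two of the three slopes agree. Fix a class that contributes $\gtrsim1$. In each of its triples, one pair agrees on some $D'\subseteq D$ with $q_{D'}\ge q_D^{1/3}$. By (1), the class has weight $\lesssim q_D^{-1/60}$. Hence $q_D\lesssim1$.

By averaging, we can fix $\xi_0,\xi_1$ and a set $\Xi$ with $\beta(\Xi)\gtrsim1$ such that each $\xi\in\Xi$ has two properties:

- $\alpha(W_{\xi_0}\cap W_{\xi_1}\cap W_\xi)\gtrsim1$;
- $\xi_0,\xi_1,\xi$ are pairwise distinct in every coordinate outside $D$.

From now on we work modulo $q'=q/q_D$. We have $q'\gtrsim q$, so $q'\ge\sqrt q$ for small $\gamma$. Let $\bar E_\xi=E_\xi\bmod q'$. For $T\subseteq D^c$, it still has at most $K\sqrt{q/q_T}$ elements in each $T$-fiber.

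Each point modulo $q'$ has $\alpha$-weight at most $P^{-2\rho(D^c)}\lesssim1/q$. Moreover, $\zeta\mapsto(\pi_{\xi_0}(\zeta),\pi_{\xi_1}(\zeta))$ is a bijection modulo $q'$. So for $\xi\in\Xi$, the triple intersection maps onto $\gtrsim q$ pairs $(u_0,u_1)\in\bar E_{\xi_0}\times\bar E_{\xi_1}$. Define the unit $\mu_\xi=(\xi-\xi_0)/(\xi-\xi_1)$ of $\mathbb Z_{q'}$. The identity
$$\pi_{\xi_0}-\mu_\xi\pi_{\xi_1}=(1-\mu_\xi)\pi_\xi$$
shows that $u_0-\mu_\xi u_1$ takes at most $K\sqrt q$ values on these pairs. Lemma 3.8(3) now gives $A_\xi\subseteq\bar E_{\xi_0}$ and $B_\xi\subseteq\bar E_{\xi_1}$, both of size $\gtrsim\sqrt q$, with
$$\mathrm d(A_\xi,\mu_\xi B_\xi)=O(\log K).\tag{2}$$

**Step 3: one set that serves many slopes.** The sets $A_\xi\times B_\xi$ have density $\gtrsim1$ in $\bar E_{\xi_0}\times\bar E_{\xi_1}$. By Cauchy–Schwarz, there are $\xi_*\in\Xi$ and $\Xi'\subseteq\Xi$, with $\beta(\Xi')\gtrsim1$, such that
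$$|A_\xi\cap A_{\xi_*}|\gtrsim\sqrt q\quad\text{and}\quad|B_\xi\cap B_{\xi_*}|\gtrsim\sqrt q\qquad(\xi\in\Xi').$$
Dilation by a unit preserves $\mathrm d$. So by (2) and the triangle inequality, each $A_\xi$ and each $B_\xi$ is at distance $O(\log K)$ from itself, and hence from any of its subsets of size $\gtrsim\sqrt q$. Passing through the intersections shows that $\mathrm d(A_\xi,A_{\xi_*})$ and $\mathrm d(B_\xi,B_{\xi_*})$ are $O(\log K)$.

Put $B=B_{\xi_*}$ and $\mathcal N=\{\mu_\xi/\mu_{\xi_*}:\xi\in\Xi'\}$. The triangle inequality along the chain $\mu_\xi B,\ \mu_\xi B_\xi,\ A_\xi,\ A_{\xi_*},\ \mu_{\xi_*}B$ gives
$$\mathrm d(\nu B,B)=O(\log K)\qquad(\nu\in\mathcal N).\tag{3}$$
In each coordinate outside $D$, the map $\xi\mapsto\mu_\xi$ is injective. Thus (1) implies $|\mathcal N\bmod q_T|\gtrsim q_T^{1/20}$ for $T\subseteq D^c$. For small $\gamma$, this exceeds $q_T^{1/50}$ whenever $q_T>(q')^{\varepsilon_0}$.

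**Step 4: sum-product growth.** Define the increasing sequence of sets
$$\mathcal N_0=\mathcal N\cup\{0\},\qquad \mathcal N_{i+1}=(\mathcal N_i+\mathcal N_i)\cup(\mathcal N_i\cdot\mathcal N_i).$$
By Theorem 3.7, each step multiplies the size by at least $(q')^{\delta_0}/2$ until the size reaches $(q')^{3/4}$. Hence $|\mathcal N_J|\gtrsim q^{3/4}$ for the absolute constant $J=\lceil2/\delta_0\rceil$.

Every $\nu\in\mathcal N_J$ is a sum $\nu_1+\dots+\nu_h$ of $h=O(1)$ terms, each a product of $O(1)$ elements of $\mathcal N$. By (3) and the triangle inequality, $\mathrm d(\nu_iB,B)=O(\log K)$. Applying Lemma 3.8(2) to $-B$ and $B\cup\nu_1B\cup\dots\cup\nu_hB$ gives
$$|B+\nu B|\lesssim|B|\qquad(\nu\in\mathcal N_J).\tag{4}$$

**Step 5: a contradiction.** We count the solutions of $b_1-b_2=\nu(b_3-b_4)$ with $b_i\in B$ and $\nu\in\mathbb Z_{q'}$. By (4) and Cauchy–Schwarz, each $\nu\in\mathcal N_J$ gives at least $|B|^4/|B+\nu B|\gtrsim|B|^3$ solutions.

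For an upper bound, let $T\subseteq D^c$ be the set of coordinates in which $b_3$ and $b_4$ agree. Then $b_1$ and $b_2$ also agree on $T$. By thinness there are at most $|B|^2K^2q/q_T$ such quadruples, and each allows at most $q_T$ values of $\nu$. Summing over $T$ gives $\lesssim q|B|^2$ solutions.

Therefore $q^{3/4}\lesssim q/|B|\lesssim q^{1/2}$. Since $K\le q^\gamma$, this is false for small $\gamma$. ∎

We fix this $\gamma$ for the rest of the paper. Weil's bound converts Lemma 4.2 into cancellation.

**Lemma 4.3.** *Let $P$ be sufficiently large and $n\le P^{\gamma/4}$. Let $\sigma$ be a subdistribution on $\{0,1\}^n$ with $\sigma(y)\le P^{-2r}$ for all $y$, and let $\beta$ be its image under a map $y\mapsto\xi(y)\in\mathbb Z_q$. Suppose that $(\alpha,\beta)$ is $\gamma$-rich. For nonzero $c_j\in\mathbb F_{p_j}$, put $\chi_y(u)=\prod_je_{p_j}(c_jg_y(u_j))$. Then*
$$\Big|\sum_{\zeta,y}\alpha(\zeta)\sigma(y)\chi_y\big(\pi_{\xi(y)}(\zeta)\big)\Big|\le P^{-\gamma r/4}.$$

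*Proof.* Again put $K=P^{\gamma r}$. Let $\alpha_\xi$ be the image of $\alpha$ under $\pi_\xi$, and put
$$F_\xi(u)=\sum_{y:\,\xi(y)=\xi}\sigma(y)\chi_y(u).$$
It suffices to bound $\sum_{\xi,u}\alpha_\xi(u)|F_\xi(u)|$.

Call $u$ *$T$-light* for $\xi$ if $\alpha_\xi(u)$ is at most a $1/(K\sqrt{q/q_T})$ fraction of the $\alpha_\xi$-weight of its $T$-fiber. The elements that are not $T$-light for any $T$ form a $K$-thin set. Since $|F_\xi|\le\beta(\xi)$, Lemma 4.2 bounds their total contribution by $1/K$.

Now fix $\xi$, $T$ and a $T$-fiber $\mathcal F$, and let $w=\alpha_\xi(\mathcal F)$. For $y\ne y'$, the polynomial $g_y-g_{y'}$ is nonconstant modulo every $p_j$. Expanding the square and applying Theorem 3.6 in each coordinate outside $T$ gives
$$\sum_{u\in\mathcal F}|F_\xi(u)|^2\le\beta(\xi)^2n^r\sqrt{q/q_T}+\beta(\xi)P^{-2r}q/q_T.$$
The $T$-light elements of $\mathcal F$ satisfy $\sum\alpha_\xi(u)^2\le w^2/(K\sqrt{q/q_T})$. By Cauchy–Schwarz, they contribute at most
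$$wK^{-1/2}\Big(\beta(\xi)n^{r/2}+\sqrt{\beta(\xi)}\,q^{1/4}P^{-r}\Big).$$
Sum over the fibers, the slopes and the $2^r$ sets $T$. We have $\sum_\xi\sqrt{\beta(\xi)}\le\sqrt q$, $\ q^{3/4}\le P^r$ and $n^{r/2}\le K^{1/8}$. The total is therefore at most $K^{-1}+2^{r+1}K^{-3/8}$, which is at most $K^{-1/4}$ for large $P$. ∎

## 5 The Extractor

We may assume that $n$ is large, because for bounded $n$ our theorems are vacuous once their constants are large enough. We use these parameters:

- $s=\lceil8/\gamma\rceil$;
- a prime $Q\in(n^s,2n^s]$ and a generator $\omega$ of $\mathbb F_Q^*$;
- $P=Q^s$, so that $\log P=O(\log n)$;
- distinct primes $p_i\in(P,2P]$, one for each $i\in\mathbb F_Q$.

All of them can be found by exhaustive search in time $\mathrm{poly}(n)$.

### 5.1 The table

For $i\in\mathbb F_Q$, define the folded Reed–Solomon symbol
$$\Gamma_\ell(x,i)=\big(g_x(i),g_x(\omega i),\dots,g_x(\omega^{\ell-1}i)\big)\in\mathbb F_Q^\ell.$$
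The next lemma uses the argument of [GR08, GUV09].

**Lemma 5.1.** *Let $\lambda\ge1$, and let $L\subseteq\mathbb F_Q^\ell$ have size at most $\lambda^\ell$. For all but at most $Q^\ell$ strings $x$, at most $n\ell\lambda$ indices $i$ satisfy $\Gamma_\ell(x,i)\in L$.*

*Proof.* We may assume $\lambda<Q$. Since $(\lfloor\lambda\rfloor+1)^\ell>|L|$, some nonzero polynomial $R$ with individual degrees at most $\lambda$ vanishes on $L$. If $x$ has more than $n\ell\lambda$ such indices, then $R(g_x(u),\dots,g_x(\omega^{\ell-1}u))$ is the zero polynomial.

The quotient $\mathbb F_Q[u]/(u^{Q-1}-\omega)$ is a field [GR08]. In it, $g_x(\omega u)=g_x(u)^Q$, and different strings $x$ give different elements. So $g_x$ is a root of $R(Z,Z^Q,\dots,Z^{Q^{\ell-1}})$, which is a nonzero polynomial of degree less than $Q^\ell$. ∎

**Algorithm 5.2 (the table).** The input is $x,y\in\{0,1\}^n$. Identify $\mathbb F_Q^s$ with $\{0,\dots,P-1\}$. For each row $i\in\mathbb F_Q$:

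1. Compute $\zeta_i(x)=(a_i,b_i)=\Gamma_{2s}(x,i)$ and $\xi_i(y)=\Gamma_s(y,i)$.
2. Output $\theta_i=g_y(a_i\xi_i+b_i)\bmod p_i$.

For independent sources $X,Y$ and a set $S$ of rows, define
$$\mathrm{bias}(S)=\max_{c}\Big|\mathbb E\prod_{i\in S}e_{p_i}\big(c_i\theta_i(X,Y)\big)\Big|,$$
where each $c_i$ ranges over the nonzero residues modulo $p_i$.

**Lemma 5.3.** *If $r\ge1$ and $X,Y$ are independent with min-entropy at least $4r\log P$, then*
$$\sum_{|S|=r}\mathrm{bias}(S)\le Q^{(1/2-\gamma/2)r}.$$

*Proof.* Consider a tuple $(i_1,\dots,i_r)$ of distinct rows. For $x$ in the support of $X$, put
$$\kappa_j(x)=\Pr\big[\zeta_{i_j}(X)=\zeta_{i_j}(x)\ \big|\ \zeta_{i_l}(X)=\zeta_{i_l}(x)\text{ for all }l<j\big].$$
Let $\rho_j(x)$ be the largest $\rho\in\{0,1/s,\dots,1\}$ with $\kappa_j(x)\le P^{-2\rho}$. Define $\rho'_j(y)$ in the same way, using $\xi$ in place of $\zeta$ and $P^{-\rho}$ in place of $P^{-2\rho}$. Put $\rho_j=\min(\rho_j(x),\rho'_j(y))$. Call the tuple *rich* for $(x,y)$ if $\sum_j\rho_j\ge(1/2-\gamma)r$, and *poor* otherwise. We split the expectation defining each bias accordingly.

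**The rich part.** Fix the tuple. The vectors $(\rho_j(x))_j$ and $(\rho'_j(y))_j$ partition the inputs into at most $(s+1)^{2r}$ rectangles. Consider a rich rectangle. Let $\alpha$ be the subdistribution of $(\zeta_{i_j}(X))_j$ on its first side, and $\sigma$ the subdistribution of $Y$ on its second side.

For any value $v_j$, consider the event that $\zeta_{i_j}(X)=v_j$ and $\kappa_j(X)\le P^{-2\rho_j}$. It is determined by the first $j$ symbols. Given the first $j-1$ symbols, it has probability at most $P^{-2\rho_j}$. Multiplying over $j\in T$ gives $\alpha(\zeta_T=v)\le P^{-2\rho(T)}$.

The same argument applies to the slopes, so the hypotheses of Lemma 4.3 hold. Over all tuples, the rich parts contribute at most
$$Q^r(s+1)^{2r}P^{-\gamma r/4}\le1.$$

**The poor part.** A *history* is a sequence of fewer than $r$ rows, together with values of their symbols $\zeta_i(X)$ that occur with positive probability. Fix a history and $\rho\in\{0,1/s,\dots,1-1/s\}$. Let $L$ be the set of values $v$ such that, for some row $i$,
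$$\Pr[\zeta_i(X)=v\mid\text{history}]>P^{-2(\rho+1/s)}.$$
Then $|L|\le QP^{2(\rho+1/s)}\le(Q^{\rho+2/s})^{2s}$. By Lemma 5.1, all but $P^2$ strings $x$ have at most $2snQ^{\rho+2/s}$ rows $i$ with $\zeta_i(x)\in L$.

Call $x$ *exceptional* if this bound fails for some history and some $\rho$. There are at most $2P^{3(r-1)}$ histories, so at most $P^{3r}$ strings are exceptional.

For $Y$, the corresponding lists have size at most $QP^{\rho+1/s}=(Q^{\rho+2/s})^s$. The same argument gives the bound $snQ^{\rho+2/s}$ on the number of rows, with at most $P^{3r}$ exceptional strings $y$. Over all tuples, exceptional inputs contribute at most $2Q^rP^{-r}\le1$.

Now fix $x$ and $y$, neither exceptional. Given $i_1,\dots,i_{j-1}$, the number of rows $i_j$ for which $\rho_j$ takes a given value $\rho$ is at most
$$3snQ^{\rho+2/s}\le3sQ^{\rho+3/s}.$$
For $\rho<1$ this follows from the two bounds above, and for $\rho=1$ it is trivial. Hence the number of poor tuples for $(x,y)$ is at most
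$$\big(3s(s+1)\big)^rQ^{(1/2-\gamma+3/s)r}\le\tfrac12Q^{(1/2-\gamma/2)r}.$$
Averaging over $(x,y)$ and adding the three contributions proves the lemma. ∎

### 5.2 The condenser

**Algorithm 5.4 ($\mathsf{Cond}$).** The parameters are $m\le n$ and $\delta$. Put $N=\lfloor Q/m\rfloor$, and fix disjoint sets $I_1,\dots,I_m$ of $N$ rows each.

1. Compute the table by Algorithm 5.2.
2. For each $j\in[m]$, approximate
$$G_j=\sqrt{2/N}\sum_{i\in I_j}\cos(2\pi\theta_i/p_i)$$
to within $\tau=\delta/10$.
3. Output the signs $w_1,\dots,w_m$ of the approximations, counting zero as positive.

The output always satisfies $w_jG_j\ge-\tau$.

For a real polynomial $\Phi$, let $\langle\Phi\rangle$ denote the mean of
$$\Psi(\vartheta)=\Phi\Big(\sqrt{2/N}\sum_{i=1}^N\cos2\pi\vartheta_i\Big)$$
for uniform $\vartheta\in(\mathbb R/\mathbb Z)^N$. The argument of $\Phi$ is symmetrically distributed, and its moments tend to those of a standard Gaussian $G$ as $n\to\infty$.

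**Lemma 5.5.** *Let $J\subseteq[m]$, and let $\Phi_j$, $j\in J$, be real polynomials whose degrees are at most a constant $d$ and whose coefficients are bounded by a constant. If $X,Y$ are independent with min-entropy at least $4d|J|\log P$, then for large $n$,*
$$\Big|\mathbb E\prod_{j\in J}\Phi_j(G_j)\Big|\le\prod_{j\in J}\big(|\langle\Phi_j\rangle|+n^{-2}\big).$$

*Proof.* The function $\Psi$ associated with $\Phi_j$ is a symmetric trigonometric polynomial. Its mean square is $O(1)$, and its frequencies $c\in\mathbb Z^N$ satisfy $\|c\|_1\le d$.

A frequency with $r\ge1$ nonzero entries has at least $\binom Nr\ge(N/d)^r$ distinct permutations, all with the same coefficient. By Parseval, that coefficient is $O((d/N)^{r/2})$. At most $(2d)^r$ frequencies share a given support of size $r$. So the absolute values of their coefficients sum to at most $(C_1/\sqrt N)^r$, for a constant $C_1$.

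Substitute $\vartheta_i=\theta_i/p_i$ and expand the product. Since $d<p_i$, a term supported on a set $S$ of rows has expectation at most $\mathrm{bias}(S)$ times its coefficient, in absolute value.

Group the terms by the set $J'\subseteq J$ of factors that contribute a nonzero frequency. The group $J'=\emptyset$ equals $\prod_j\langle\Phi_j\rangle$. By Lemma 5.3, any other group is bounded by
$$\prod_{j\in J\setminus J'}|\langle\Phi_j\rangle|\cdot\sum_{r=|J'|}^{d|J|}\Big(\frac{C_1Q^{1/2-\gamma/2}}{\sqrt N}\Big)^r.$$
We have $N\ge Q/(2n)$ and $Q^{\gamma/2}\ge n^4$, so the ratio in this geometric sum is at most $n^{-2}/2$. The sum is therefore at most $n^{-2|J'|}$. Adding over $J'$ gives the claim. ∎

We also need a polynomial upper bound for a half-line. Such polynomials are standard [DGJSV10], and the short proof below uses the mollification method of [KNW10].

**Lemma 5.6.** *There is a polynomial $\Phi\ge0$, depending only on $\delta$, with $\Phi\ge1$ on $[-\tau,\infty)$ and $\mathbb E\,\Phi(G)\le1/2+\delta/2$.*

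*Proof.* Let $\phi$ be the convolution of $\mathbf 1_{[-2\tau,\infty)}$ with the Fejér density $(1-\cos Ru)/(\pi Ru^2)$. Then $0\le\phi\le1$. For large $R$, we have $\phi\ge1-\tau$ on $[-\tau,\infty)$ and $\phi\le\tau$ on $(-\infty,-3\tau]$. Thus $\mathbb E\,\phi(G)\le1/2+3\tau$.

The Fourier transform of the density is supported on $[-R,R]$, so $|\phi^{(d)}|\le R^d$. For even $d$, let $\Phi(u)$ be the Taylor polynomial of $\phi$ at $0$ of degree $d-1$, plus $\tau+(Ru)^d/d!$. Then
$$\tau+\phi(u)\le\Phi(u)\le\tau+\phi(u)+2(Ru)^d/d!.$$
The last term has Gaussian mean $2(R^2/2)^{d/2}/(d/2)!$, which is at most $\tau$ for large $d$. ∎

**Proof of Theorem 1.6.** For every $w$, the indicator of the event $\mathsf{Cond}(X,Y)=w$ is at most $\prod_j\Phi(w_jG_j)$. If $k\ge4dm\log P$, where $d=\deg\Phi$, then Lemma 5.5 bounds the expectation of this product by $(\langle\Phi\rangle+n^{-2})^m$. For large $n$ this is at most $(1/2+\delta)^m$. ∎

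From now on take $\delta=0.03$, so that $1/2+\delta<2^{-0.9}$. Let $C_0\ge1$ be a sufficiently large absolute constant. We need two further properties of the condenser. The first follows from Barak's argument that two-source extractors are strong (see [Rao07, CG25]).

**Lemma 5.7.** *Put $k_0=C_0m\log n$. If $H_\infty(X)\ge k_0$, then $H_\infty(\mathsf{Cond}(X,y))\ge0.9m$ for all but at most $2^{k_0+m}$ strings $y$.*

*Proof.* Fix $w$, and consider the strings $y$ with $\Pr[\mathsf{Cond}(X,y)=w]>2^{-0.9m}$. If there were at least $2^{k_0}$ of them, the uniform distribution on them would contradict Theorem 1.6. Take the union over $w$. ∎

The second property concerns outputs that are too long for Theorem 1.6.

**Lemma 5.8.** *Let $1\le t\le m\le n$. If $X,Y$ are independent with min-entropy at least $C_0t\log n$, then $\Pr[\mathsf{Cond}(X,Y)=w]\le(C_0t/m)^t$ for every $w$.*

*Proof.* Put $\Lambda_j=\Phi(w_jG_j)-\langle\Phi\rangle$ and
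$$F=\Big(\sum_{J\subseteq[m],\,|J|=t}\ \prod_{j\in J}\Lambda_j\Big)^2.$$
When the output is $w$, every $\Lambda_j$ is at least $1/3$, so $F\ge9^{-t}\binom mt^2$.

Expand the square. By Lemma 5.5, the term indexed by $(J,J')$ has expectation at most $B^tn^{-2|J\triangle J'|}$, for an absolute constant $B\ge1$. For each $J$, at most $n^{2a}$ sets $J'$ have $|J\triangle J'|=2a$. Thus $\mathbb EF\le2B^t\binom mt$. Markov's inequality and $\binom mt\ge(m/t)^t$ finish the proof. ∎

### 5.3 Three sources

For $k\ge8C_0\log n$, set $m=2\lfloor k/(8C_0\log n)\rfloor$. Then $m=\Theta(k/\log n)$ and $k_0+m\le k/2$.

**Algorithm 5.9 ($\mathsf{IExt}$).** The input is $x,y,z\in\{0,1\}^n$.

1. Compute $\mathsf{Cond}(x,y)$ and $\mathsf{Cond}(z,y)$, and view them as elements of $\mathbb F_{2^m}$.
2. Output the first $m/2$ bits of their product.

**Proof of Theorem 1.3.** Let $V=\mathsf{IExt}(X,Y,Z)$. By Lemma 5.7, except with probability $2^{1-k/2}$ over $Y=y$, both $\mathsf{Cond}(X,y)$ and $\mathsf{Cond}(Z,y)$ have min-entropy at least $0.9m$. They are independent. By Theorem 3.4, $V$ is $(2^{-0.15m}+2^{1-k/2})$-uniform given $(X,Y)$, and also given $(Y,Z)$. This proves the first statement.

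Now let $k\ge C_\eta\log^2n$. Then $V$ is long enough to seed the extractors of Theorem 3.3 with error $2^{-\Omega(m)}$. Output
$$\big(\mathsf{Ext}((X,Y),V),\ \mathsf{Ext}(Z,V)\big),$$
taking $(1-\eta/4)2k$ bits and $(1-\eta/4)(k-2m)$ bits respectively. The total length is at least $(3-\eta)k$.

Apply Lemma 3.2 with $A=Z$, $B=X$ and $\Pi=(Y,\mathsf{Cond}(Z,Y))$. By Lemma 3.1, $Z$ retains min-entropy $k-2m$ except with probability $2^{-m}$. So the second component is $2^{-\Omega(m)}$-uniform given $(X,Y,V)$, which determines the first component. The first component is itself $2^{-\Omega(m)}$-close to uniform, because $V$ is $2^{-\Omega(m)}$-uniform given $(X,Y)$. ∎

**Proof of Theorem 1.4.** With the same $m$, compute
$$R=\mathsf{Cond}(X,Y_1),\qquad V=\mathsf{Raz}(R,Y_2),\qquad (V',E)=\mathsf{Ext}(X,V),\qquad E'=\mathsf{Ext}(Y_2,V').$$
Both seeded extractors are set for min-entropy $k-2m$. The string $V'$ has $m$ bits, and $E$ and $E'$ have $(1-\eta)k$ bits each. The output is $E\oplus E'$. Below, "uniform" means $2^{-\Omega(m)}$-uniform.

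Fix $Y_1=y_1$ such that $R$ has min-entropy at least $0.9m$. By Lemma 5.7, this excludes probability at most $2^{-k/2}$. By Theorem 3.5, $V$ is uniform given $R$.

Lemmas 3.1 and 3.2, with $\Pi=R$, show that $(V',E)$ is uniform given $(Y_2,R)$. Since $E'$ is determined by $(Y_2,V')$, the output is uniform given $Y$.

Next take $\Pi=(R,V)$. Given $\Pi$, the sources $X$ and $Y_2$ are independent, and $V'$ is a uniform function of $X$. The same two lemmas show that $E'$ is uniform given $(X,\Pi)$. Since $(X,\Pi)$ determines $E$, the output is uniform given $X$. ∎

### 5.4 Smaller min-entropy

We shorten the sources in stages and then apply Theorem 1.3. Each stage uses the sampling step of [Li15].

**Proof of Theorem 1.5.** Put $\lambda=\log^\eta n+\log k$ and $h=k/(4C_0\lambda)$. By choosing $C_\eta$ large, we may assume that $\lambda$ and $h/\log n$ exceed any required constant.

At the start of stage $i$, we hold two independent sources of length $n_i\le n$. Up to error $2^{-\Omega(h)}$, each has min-entropy at least $k/2$. Initially $n_0=n$. Let $A\ge2$ be an absolute constant, specified below. We stop if $n_i\le k^{2A}$, and in any case after $\lceil1/\eta\rceil$ stages.

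**One stage.** Apply Lemma 5.8 to the two sources, with
$$t=\Big\lfloor\frac{k}{2C_0\log n_i}\Big\rfloor\ge1,\qquad m=\lceil k\,n_i^{1/\lambda}\rceil\le n_i.$$
The output $R$ has $m$ bits and min-entropy at least $t\log n_i/\lambda\ge h$.

Take two extractors from Theorem 3.3:

- $\mathsf{Ext}_1$ is an $(h/2,1/4)$-extractor on $m$ bits, with seed length $O(\log m)$ and output length $h/4$.
- $\mathsf{Ext}_2$ is a strong $(k,\varepsilon)$-extractor on $n$ bits, with seed length $h/4$, output length $k/2$ and $\varepsilon=2^{-\Omega(h)}$.

For an unused source $Z$, let $Z'$ be the concatenation of $\mathsf{Ext}_2(Z,\mathsf{Ext}_1(R,u))$ over all seeds $u$.

Call a seed $v$ *bad* if $\mathsf{Ext}_2(Z,v)$ is more than $\sqrt\varepsilon$ from uniform. Bad seeds have density at most $\sqrt\varepsilon<3/4$. By the extractor property of $\mathsf{Ext}_1$, fewer than $2^{h/2}$ values of $R$ produce only bad seeds. So, except with probability $2^{-h/2}$ over $R$, some block of $Z'$ is $\sqrt\varepsilon$-close to uniform. In that case $Z'$ is $\sqrt\varepsilon$-close to having min-entropy $k/2$.

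Do this for two unused sources, or for three in the last stage. Once $R$ is fixed, the new sources are independent.

**The number of stages.** The new length is $n_{i+1}=m^{O(1)}k\le(k\,n_i^{1/\lambda})^A$, which defines $A$. Since $n_i>k^{2A}$ and $\lambda\ge2A$, we have $n_{i+1}\le n_i$. By induction,
$$\log n_i\le2A\log k+(A/\lambda)^i\log n.$$
So when we stop, $\log n_i=O(\log k)$.

**The final step.** Apply Theorem 1.3 to the three short sources, or to three original sources if no stage was needed. This gives $\Omega(k/\log k)$ bits with total error $2^{-\Omega(h)}$. Use them as the seed of Theorem 3.3 on one more source, and output $0.9k$ bits. At most $2\lceil1/\eta\rceil+4$ sources are used. ∎

## 6 Conclusions and Open Problems

Three sources suffice for error $\varepsilon$ at min-entropy $O(\log n\cdot\log(1/\varepsilon))$, against the optimum $O(\log n+\log(1/\varepsilon))$. The gap has a clear origin in our proof. Lemma 5.5 is applied to $\Theta(\log(1/\varepsilon))$ sums at once, and each sum costs $\Theta(\log n)$ bits of entropy. Theorem 1.5 reduces this loss by using more sources, but we do not know how to remove it.

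The simplest open case is a three-source extractor with min-entropy $O(\log n)$ and error $n^{-\Omega(1)}$. Beyond it lies the problem of negligible error from two sources of polylogarithmic entropy.
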